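\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\pa}{\partial}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\be}{\mathbf{e}}
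\newcommand{\bj}{\mathbf{j}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\aaa}{\mathsf{a}}
\newcommand{\bbb}{\mathsf{b}}
\newcommand{\ww}{\mathsf{w}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\tl}{\tilde\ell}
\newcommand{\quadr}{\mathrm{quad}}
\newcommand{\oct}{\mathrm{oct}}
\newcommand{\test}{\mathrm{test}}
\DeclareMathOperator{\sech}{sech}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Instability of the semimajor axes\\ in the lunar three-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\emph{Abstract. } Consider the spatial three-body problem in the lunar regime: two light bodies form a tight pair, which revolves far away from a heavy third body. The two semimajor axes are then constant at every order of perturbation theory. We show that, for an open set of masses, they nevertheless undergo Arnold diffusion. They can change by arbitrarily large factors and follow prescribed itineraries, while the ellipses remain widely separated and both eccentricities stay away from $1$. The exponentially small transversality which this requires is obtained by continuing a secular homoclinic solution to complex times, until two of the mutual distances vanish together.

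\section{Introduction}

The semimajor axes are the most stable of the elliptic elements. They are conjugate to the fast angles, so averaging turns them into first integrals. Arnold~\cite{Arn} conjectured that his mechanism of instability is nevertheless at work in the three-body problem. In the lunar regime, F\'ejoz and Guardia~\cite{FG} found the hyperbolic part of such a mechanism, a horseshoe of the secular system. They raised the problem of using it to change a semimajor axis by a large amount, and they identified the obstacle: in the directions conjugate to the mean anomalies, the splitting of separatrices is exponentially small.

Later works have gone round this obstacle. In the four-body problem, Clarke, F\'ejoz and Guardia obtained a drift of eccentricities and inclinations~\cite{CFG1}, and then of the outermost semimajor axis~\cite{CFG2}. In the latter work the last planet is so remote that its mean anomaly is slower than the secular angles of the others, and the drift takes a polynomial time. With three bodies, large instabilities have been found close to parabolic motions~\cite{DKRS,GPS,GMPS,GP} and close to collisions~\cite{Bol}. They have also been studied along a mean motion resonance, where the semimajor axis is almost constant~\cite{FGKR,GKMR}. Capi\'nski and Gidea~\cite{CG} gave a computer-assisted proof of a transfer of energy along orbits homoclinic to Lyapunov orbits, far from the Keplerian approximation.

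In this paper we solve the problem of~\cite{FG} for an open set of masses, in which the two inner masses are small (Theorem~\ref{thm:main}). As far as we know, it is the first proof of a large drift of the semimajor axes of two widely separated, non-degenerate ellipses. The case of arbitrary fixed masses is not covered.

The proof bounds the splitting from below without computing it on the real domain. We borrow several ideas. That an exponentially small splitting becomes visible near a complex singularity of the separatrix is due to Lazutkin~\cite{Laz}. The role of complex collisions in the perturbing function goes back to Poincar\'e~\cite[Chap.~VI]{Poi}, and the exponentially small energy exchange in a single distant encounter was computed at the first order in~\cite{Heg,RH}. We also use scattering maps~\cite{DLS}, several homoclinic channels at once as in~\cite{GT}, and the transversality--torsion mechanism~\cite{Cre}.

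\section{The lunar regime and its secular Hamiltonian}

Let the gravitational constant and the total mass $m_0+m_1+m_2$ equal $1$, and put
\[
\mu=m_0+m_1,\qquad \sigma_j=\frac{m_j}{\mu}\ (j=0,1),\qquad
\eps^2=\frac{\sigma_0\sigma_1}{m_2},\qquad \al=\mu\eps^2 .
\]
Let $q$ go from body $0$ to body $1$, and $S$ from their center of mass to body $2$. Write the conjugate momenta as $\mu m_2\eps P$ and $\mu m_2Y$. After division by $\mu m_2$, the Hamiltonian is
\begin{gather}
H=\frac{P^2}{2}-\frac{\al}{|q|}+\frac{Y^2}{2}-\frac1{|S|}+\eps^2V,\label{eq:H}\\
V=-\frac{m_2}{\sigma_0}\Big(\frac1{|S-\sigma_0q|}-\frac1{|S|}\Big)
-\frac{m_2}{\sigma_1}\Big(\frac1{|S+\sigma_1q|}-\frac1{|S|}\Big).\notag
\end{gather}
We use the symplectic form $dP\wedge dq+\eps^{-1}dY\wedge dS$, which amounts to dividing the physical time by $\eps$. We fix the energy $H=-1/2$ and the angular momentum $|S\times Y+\eps\, q\times P|=C$. In the Keplerian approximation, the semimajor axes $a_1,a_2$ and the outer eccentricity $e_2$ are then tied by
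\[
\frac{\al}{a_1}+\frac1{a_2}=1,\qquad a_2(1-e_2^2)=C^2 .
\]
Our result is that the system can move freely along this curve.

\begin{theorem}\label{thm:main}
Fix $C>0$, $\max(1,C^2)<A^-<A^+$ and $1<p<21/20$. Assume that $m_0$ is small enough and
\begin{equation}\label{eq:masses}
m_0^{21/20}\le m_1\le m_0^{p}.
\end{equation}
For every sequence $(A_k)_{k\in\ZZ}$ in $[A^-,A^+]$, the spatial three-body problem has a collisionless solution, with the above energy and angular momentum, whose osculating elements satisfy
\[
a_2(t_k)=A_k+o(1)\quad\text{at times such that}\quad 0<t_{k+1}-t_k\le\exp(m_1^{-3}).
\]
At all times,
\[
A^--o(1)\le a_2\le A^++o(1),\qquad
\frac{a_1}{m_1}=\frac{a_2}{a_2-1}+o(1),\qquad
e_2^2=1-\frac{C^2}{a_2}+o(1),\qquad e_1\le0.95 .
\]
The terms $o(1)$ tend to $0$ uniformly as $m_0\to0$.
\end{theorem}

For example, take $C=1$, $A^-$ close to $1$ and $A^+$ large. Then both axes change by arbitrarily large factors, and $e_2$ goes from nearly $0$ to nearly $1$, although $a_1/a_2=O(m_1)$ throughout. The ratio of the mean motions is of order $1/(\eps\al)$, so the number of mean motion resonances which are crossed tends to infinity. By Lemma~\ref{lm:av} below, the drift takes longer than any power of $1/m_1$.

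\medskip\emph{Conventions.} Under \eqref{eq:masses}, $\eps\to0$, $\al\sim m_1$ and $\eps^B\le\al\le\eps^{30}$. The letter $B$ denotes large constants, which may change from line to line but never depend on the order of averaging $M$ introduced below. A quantity is \emph{tame} if it is $O(\eps^{-B})$. We take $M$ large with respect to all the $B$'s, and then $\eps$ small. The letter $c$ denotes positive constants, and $f\asymp g$ means that $|f/g|$ is bounded above and below. In expansions, $m_2$ and $\al$ are treated as parameters, and $\sigma_1=O(\eps^2)$ is determined by $\sigma_0\sigma_1=\eps^2m_2$. For a complex vector, $|q|$ is the analytic continuation of $\sqrt{q\cdot q}$, and norms are written $\|q\|$.

\subsection{Regularization}

Put $\nu^2=1+Y^2-2/|S|=1-1/a_2$. Up to a change of time, our flow is that of
\[
\HH=|q|\big(\tfrac12(P^2+\nu^2)+\eps^2V\big)\quad\text{on the level }\HH=\al .
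\]
The flow of $(q\cdot P)\log\nu$ provides a symplectic substitution $q=Q/\nu$, $P=\nu\tilde P$, which preserves the outer ellipse and shifts its mean anomaly $\ell$ by $O(\eps\,Q\cdot\tilde P)$. It gives
\[
\HH=\nu L+\eps^2W,\qquad L=\tfrac12|Q|(\tilde P^2+1),\qquad W=|Q|V/\nu .
\]

We use the Kustaanheimo--Stiefel regularization in the following form (see \cite{Kum,Zha}). The fifteen functions
\[
|Q|,\quad Q,\quad |Q|\tilde P,\quad Q\cdot\tilde P,\quad L,\quad
\bG=Q\times\tilde P,\quad \bA=\tfrac12(\tilde P^2-1)Q-(Q\cdot\tilde P)\tilde P
\]
are quadratic forms in the regularizing variables. They embed the complex inner phase space into a cone $\OO\subset\CC^{15}$, isomorphic to the cone of traceless $4\times4$ matrices of rank at most one. Outside its vertex, $\OO$ is smooth and symplectic, with a linear Poisson bracket. We write $X$ for its points. The flow of $L$ is linear and $2\pi$-periodic. We call its time $\varphi$, and choose a norm invariant for real $\varphi$. Its orbits are
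\begin{equation}\label{eq:ellipse}
Q=-\bA+L\frac{\bA}{|\bA|}\cos u+\frac{\bG\times\bA}{|\bA|}\sin u,
\qquad \bA^2+\bG^2=L^2,\quad \bA\cdot\bG=0,
\end{equation}
where $u$ is the eccentric anomaly. Let $g$ be the argument of the pericenter and $h$ the longitude of the node. Where $\bA^2$, $\bG^2$ and $G_x^2+G_y^2$ do not vanish, $(u,L)$ and $x=(g,|\bG|,h,G_z)$ are Darboux coordinates on $\OO$.

To reduce by rotations, we express $X$ in the frame of the outer ellipse, with the first axis towards the pericenter and the third one, $\bz$, along the normal. The outer angular momentum is $C+O(\eps\|X\|)$, and $(X,\ell,\nu)$ are coordinates on the reduced space. Its symplectic form is
\begin{equation}\label{eq:form}
\Omega_\OO+d\La\wedge d\ell+O(\eps)\,dG_x\wedge dG_y,\qquad \La=\sqrt{a_2}/\eps .
\end{equation}
The last term is the area form of the sphere on which the total angular momentum moves in this frame. In particular $\{\ell,\nu\}=\eps a_2^{-3/2}/\nu$. The system is reversible, the reversor being the change of sign of the momenta composed with the reflection in the $xz$-plane.

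\subsection{Averaging in the complex domain}

We need to average on a domain of fixed size, although $\|X\|\asymp\al$ on real solutions. The outer Keplerian motion $S(\ell)$, with angular momentum $C$, is holomorphic for $|\Im\ell|<\Im\ell_*$, where
\[
\ell_*=i\Big(\operatorname{arccosh}(1/e_2)-\sqrt{1-e_2^2}\Big).
\]
It is continuous on the closed strip, where $|S|$ vanishes only at $\pm\ell_*+2\pi\ZZ$. Let $\nu$ range near the real interval of interest, and $X$ in a small fixed ball of $\OO$. Let $\UU$ be the set of such $(X,\ell,\nu)$ for which $|\Im\ell|<\Im\ell_*$ and
\[
\big(S(\ell')-tQ/\nu\big)^2\neq0
\]
for all $t\in[0,1]$, all $Q$ on the real $\varphi$-orbit of $X$, and all $\ell'$ on the vertical segment from $\ell$ to the real axis.

\begin{lemma}\label{lm:av}
For every $M$ there is a real, reversible, symplectic transformation $\Phi$, holomorphic near any given compact subset of $\UU$ when $\eps$ is small, which moves $(X,\ell)$ by $O(\eps)$ and $\nu$ by $O(\eps^2)$, and such that
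\[
\HH\circ\Phi=\HH_0+O(\eps^{3M}),\qquad \HH_0=L\big(\nu+\eps^2K(X,\nu)\big).
\]
The function $K$ is holomorphic and uniformly bounded on a fixed ball, and commutes with $L$. With $\be=\bA/L$ and $\bj=\bG/L$,
\begin{gather}
K=-c_2L^2\big(F_\quadr-\tfrac16+c_3LF_\oct\big)+O(\eps\|X\|^3+\|X\|^4),\label{eq:K}\\
F_\quadr=\tfrac12(2\be^2+j_z^2-5e_z^2),\qquad
F_\oct=e_x(8\be^2-1-35e_z^2+5j_z^2)+10e_zj_xj_z,\notag
\end{gather}
where $c_2(\nu)>0$ and $c_3(\nu)\ne0$.
\end{lemma}

\begin{proof}
First average over $\varphi$, by finitely many Lie transforms whose generating functions have zero mean. This is possible because $\UU$ is $\varphi$-invariant. We claim that the averaged Hamiltonian is divisible by $L$.

Suppose that it equals $LU+\eps^jF+O(\eps^{j+1})$, with $U=\nu+O(\eps^2)$. On the level $\HH=0$, and away from $|q|=0$, the orbits of $\HH$ are those of \eqref{eq:H} with $\al=0$, and the latter system has no singularity at $|q|=0$. Take a small $X$ with $L=0$, such that $|Q|\neq0$ on its real $\varphi$-orbit. The mean of $|Q|$ is $L=0$, so the time $\int|q|\,d\varphi$ describes a small closed loop. Integrating the regular system along this loop, we see that the nearby orbits of $\HH$ on the level $0$ are closed, for all small $\eps$. On the other hand, one turn changes a $\varphi$-invariant function $E(X)$ by $2\pi\eps^j\{E,F\}/\nu+O(\eps^{j+1})$. Hence $F$ commutes with all such functions on $\{L=0\}$, and is locally constant in $X$ there. It vanishes at the vertex. So it vanishes on $\{L=0\}$ for small $X$, and then in $\UU$, which is star-shaped in $X$. As $dL\ne0$ outside the vertex, $F/L$ is holomorphic. The claim follows by induction.

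The averaged Hamiltonian is thus $L(\nu+\eps^2W_1)$. Now average $\nu+\eps^2W_1$ over $\ell$. Since $\{\ell,\nu\}\asymp\eps$, the first generating function is $O(\eps)$ and each step gains a factor $\eps$. The generating functions commute with $L$. They are primitives in $\ell$ of functions of zero mean, so they are holomorphic on $\UU$. The means are taken over real $\ell$, so they are holomorphic on the whole ball.

Finally, $W=O(\|X\|^3)$, and its cubic part does not depend on $\eps$. A bracket lowers the total degree in $X$ by at most one, and $\{\cdot,\nu L\}-\nu\pa_\varphi$ contains the factor $\eps L$. So $K$ differs from the double average of $W/L$ at $\eps=0$ by $O(\eps\|X\|^3)$. The terms of degrees $2$ and $3$ of this average are the classical quadrupolar and octupolar terms (see~\cite{FG}). The latter is proportional to $e_2\neq0$.
\end{proof}

\section{The secular phase portrait}

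The functions $L$ and $\nu$ are first integrals of $\HH_0$, and $L\asymp\al$ on the level $\al$. Modulo $\varphi$ and $\ell$ we get the \emph{secular flow} of $(\be,\bj)$. In a suitably rescaled time $s$, with $ds/d\ell\asymp\eps\al$, it is given up to $O(\eps\al)$ by
\[
\bj'=\bj\times\nabla_\bj F+\be\times\nabla_\be F,\quad
\be'=\bj\times\nabla_\be F+\be\times\nabla_\bj F,\qquad
F=F_\quadr+\beta F_\oct,\quad\beta=c_3L .
\]

\subsection{The separatrix and its complex singularities}

Let $\Ga\in[1/4,1/2]$ and $\la=\sqrt{6-10\Ga^2}$. For $\beta=0$, the level $F=\Ga^2/2$ contains the hyperbolic periodic orbit $\be=0$, $j_z=\Ga$ of Jefferys and Moser~\cite{JM}. Substitution in the equations shows that it has the homoclinic solutions
\begin{equation}\label{eq:sep}
\begin{gathered}
e_z=\frac{\la\sech\la s}{\sqrt{15}},\qquad
e_x+ie_y=\frac{\la\sech\la s}{\sqrt{10}}\,e^{i(\ga-\Ga s)},\\
j_z=\Ga,\qquad
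j_x+ij_y=\sqrt{\tfrac23}\,\Big(-\Ga+\frac{i\la}2\tanh\la s\Big)e^{i(\ga-\Ga s)} .
\end{gathered}
\end{equation}
Call $\PP_\infty$ the continuation of this periodic orbit for the secular flow. The next lemma is the splitting found in \cite{FG,CFG1}. We include its short proof.

\begin{lemma}\label{lm:mel}
The orbit $\PP_\infty$ has two symmetric homoclinic orbits, $O(\al)$-close to \eqref{eq:sep} with $\ga=0$ and $\ga=\pi$. Along them its invariant manifolds meet, within the energy level, at an angle $\asymp\al$.
\end{lemma}

\begin{proof}
At $s=0$, $\ga\in\{0,\pi\}$, the surface \eqref{eq:sep} is transverse to the fixed set $e_y=j_y=0$ of the reversor. This gives the two orbits. Along \eqref{eq:sep},
\[
F_\oct=\Re\Big[\frac{\la\sech\la s}{\sqrt{10}}e^{i(\ga-\Ga s)}
\Big(-1-\tfrac53\Ga^2-\la^2\sech^2\la s+\tfrac{10}3i\Ga\la\tanh\la s\Big)\Big].
\]
Integrating by parts, we may replace $\la^2\sech^2\la s$ by $(\la^2+\Ga^2)/2$, and $\la\tanh\la s$ by $-i\Ga$. The Melnikov potential is therefore
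\[
\frac{\pi(37\Ga^2-24)}{6\sqrt{10}\,\cosh(\pi\Ga/2\la)}\cos\ga ,
\]
whose critical points $0$ and $\pi$ are non-degenerate.
\end{proof}

The solutions \eqref{eq:sep} have a pole at $s=i\pi/2\la$. The octupolar term moves it in opposite directions for the two homoclinic orbits. Fix a small $\de>0$ and put, for $\ga\in\{0,\pi\}$,
\[
\chi_\ga=\ga-\frac{i\pi\Ga}{2\la},\quad \bn=(\cos\chi_\ga,\sin\chi_\ga,0),\quad
s_\ga=\frac{i\pi}{2\la}-\frac{11i}{\sqrt{10}}\,\beta\cos\chi_\ga\log\frac\de L,\quad
w=\frac1{i(s-s_\ga)} .
\]

\begin{lemma}\label{lm:pole}
A real secular orbit which is $O(\al)$-close to \eqref{eq:sep} at $s=0$ extends holomorphically to $|\Re s|\le1$, $0\le\Im s\le\Im s_\ga-L/3\de$. There,
\begin{equation}\label{eq:pole}
\be=w\Big(\frac{\bn}{\sqrt{10}}+\frac{\bz}{\sqrt{15}}+O(\de+|w|^{-1})\Big),\qquad
\bj=w\Big(\frac{i\,\bz\times\bn}{\sqrt6}+O(\de+|w|^{-1})\Big).
\end{equation}
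Where $w$ is large, $u$ differs from a linear function of time, with real slope, by a bounded function of $s$.
\end{lemma}

\begin{proof}
At a fixed distance from the pole, the orbit stays $O(\al)$-close to \eqref{eq:sep}. Near the pole we use the Darboux coordinates, and take $\ww=\sqrt6\,|\be|$ as the independent variable, in the sector $|\arg\ww|\le3\pi/4$, $\ww_0\le|\ww|\le4\de/L$, with $\ww_0$ large. On \eqref{eq:sep}, $\ww=\la\sech\la s$. We have
\[
F_\quadr=\tfrac12\be^2\big(2-5(1-j_z^2/\bj^2)\sin^2g\big)+\tfrac12j_z^2,\qquad \bj^2=1-\be^2,
\]
and by \eqref{eq:K} the rest of the Hamiltonian is $\beta F_\oct+O(\eps\al|\ww|^3+\al^2|\ww|^4)$. The last term of \eqref{eq:form} contributes errors of the same order as this remainder. Therefore
\[
\ww'\asymp\ww^2,\qquad j_z'=O(\al|\ww|^3),\qquad h'=O(|j_z|+\al|\ww|^2).
\]
It follows, by continuation in the sector, that $j_z=\Ga+O(\al|\ww|^2)$ and that $h$ is within $O(\al|\ww|)$ of its unperturbed value. By conservation of energy the same holds for $g$, and $\sin^2g$ is close to $2/5$. Since $L^2F_\quadr$ is an even quadratic polynomial in $L$ at fixed $x$, the secular part of $u'$ is $O(1+\al|\ww|^2)$, whose integral is bounded.

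It remains to compute $s(\ww)$. The velocity $\ww'$ is a function of $\ww$ times $\pa_gF$. The leading part of $F/\be^2$ is $f_2(g)+\beta|\be|f_3(g)\cos h$, with
\[
f_2=1-\tfrac52\sin^2g,\qquad f_3=(8-35\sin^2g)\cos g .
\]
On the energy level, the octupolar term thus multiplies $\pa_gF$ by $1+\beta|\be|(f_3/f_2')'\cos h$ at the first order. At $\sin^2g=2/5$ we have $(f_3/f_2')'=11\cos g$. Hence
\[
\ww'=-i\ww\sqrt{\ww^2-\la^2}\,
\Big(1+\frac{11}{\sqrt{10}}\beta\ww\cos\chi_\ga+O(\al+\eps\al|\ww|+\al^2|\ww|^2)\Big).
\]
Integration gives
\[
s=s_\ga+\frac1{i\ww}+O(|\ww|^{-3})+O\big(\al(1+|\log(L\ww/\de)|)\big).
\]
So $\ww=w(1+O(\de+|w|^{-2}))$, and by Rouch\'e's theorem the sector covers the required values of $s$. Formula \eqref{eq:pole} follows from the leading terms of \eqref{eq:sep}.
\end{proof}

As $\cos\chi_\pi=-\cos\chi_0$ is real and non-zero, $\Im(s_0-s_\pi)\asymp\al\log\al$, with a sign which does not depend on $\nu$ or $\Ga$. We call \emph{test excursion} the homoclinic orbit with the lower singularity, which we denote by $s_\test$. The other one is the \emph{reference excursion}. Along the reference excursion,
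\begin{equation}\label{eq:small}
\|\bA\|+\|\bG\|=O(1/|\log\al|)\qquad\text{for }|\Im s|\le\Im s_\test .
\end{equation}

\subsection{Long periodic orbits and their resonances}

A secular periodic orbit lifts to an invariant $3$-torus of $\HH_0$. Its actions are $I=(L,\La)$ and a third one, $J$, which on the level $\HH_0=\al$ is a function of $I$. For $\PP_\infty$ we call this function $\JJ_\infty$. With a suitable choice of cycle $\JJ_\infty=L(\Ga+O(\al))$, and from now on we define $\Ga=\JJ_\infty/L$. Put $l=L/\al$. Solving $\HH_0=\al$ for $\La$, with the classical value of the quadrupolar coefficient, gives
\begin{equation}\label{eq:La}
\eps\La=f_0(l)+\eps^2\al^2\Big(\frac{l^4(3\Ga^2-1)}{8C^3}+o(1)\Big),\qquad f_0(l)=\frac l{\sqrt{l^2-1}} .
\end{equation}
We use $(l,\Ga)$ as coordinates for $I$, with $l$ in a compact interval whose image by $f_0^2$ is a neighborhood of $[A^-,A^+]$. In this subsection, remainders are holomorphic on a fixed complex neighborhood of this rectangle, so they may be differentiated.

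\begin{lemma}\label{lm:per}
For $n\ge1/\eps$ and each $I$, there is a symmetric hyperbolic periodic secular orbit $\PP_n$, made of one reference excursion and $n$ turns near $\PP_\infty$. There is a heteroclinic orbit from $\PP_n$ to $\PP_{n'}$, $n'\geq1/\eps$, all of whose excursions are reference ones except for one test excursion. Along these orbits, the stable and unstable directions make an angle at least $c\al$. The action of $\PP_n$ is
\begin{equation}\label{eq:Jn}
\JJ_n=n\JJ_\infty+\JJ_{\rm h}+O(e^{-cn}),\qquad \JJ_{\rm h}=L\big(\AAA(\Ga)+o(1)\big),\qquad\AAA''\ne0 .
\end{equation}
If $n$ is tame, the Hessian of $\JJ_n(I)$ and its inverse are tame.
\end{lemma}

\begin{proof}
Put the return map near $\PP_\infty$ in Moser's normal form~\cite{Mos}. A segment of $n$ iterates is determined by its initial stable and final unstable coordinates, and its two other end coordinates are $O(e^{-cn})$. As in~\cite{Shi}, the matching equations of an itinerary are then an exponentially small perturbation of the uncoupled equations defining the homoclinic points. By Lemma~\ref{lm:mel}, the linearizations of the latter have inverses $O(1/\al)$. This gives existence and uniqueness, hence symmetry. It also shows that, along the excursions, the orbits and their invariant directions are exponentially close to the homoclinic ones.

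Formula \eqref{eq:Jn} follows, $\JJ_{\rm h}$ being the action of the reference excursion. The derivative of an action with respect to the energy $\Ga^2/2$ is the corresponding time divided by $2\pi$. Along \eqref{eq:sep}, the argument of $j_x+ij_y$ turns at the rate $-\Ga$, with an additional total shift $-2\arctan(\la/2\Ga)$. So $\AAA'=-\pi^{-1}\arctan(\la/2\Ga)$ up to a constant, and $\AAA''\neq0$.

Finally, solving $J=\JJ_n(I)$ for $\La$ gives \eqref{eq:La} with $\Ga$ replaced by $J/nL$. The Hessian of $\eps\La$ with respect to $(l,J/n\al)$ has determinant $\asymp\eps^2\al^2$. The Hessian determinants of two graph representations of the same surface differ by a power of $\pa_J\La$, and $\pa_J\La$ and its inverse are tame.
\end{proof}

The drift has to cross the resonances of any one of these families of tori. We will avoid them by changing $n$. Put $k_*=\lceil\al^{-6}\rceil$, $n_0=(2k_*+1)^2$, and $D_k=k_1\pa_L+k_2\pa_\La$ for $k\in\ZZ^2$.

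\begin{lemma}\label{lm:res}
There are $\rho=\eps^B$ and $\Ga_0\in(1/4,1/2)$ such that, at every point of the segment $\Ga=\Ga_0$, some $n\in[n_0,2n_0]$ satisfies
\[
\operatorname{dist}(D_k\JJ_n,\ZZ)\ge\rho\qquad\text{for all }0<\|k\|_\infty\le k_* .
\]
\end{lemma}

\begin{proof}
Here the constants do not depend on $\rho$. Suppose that the condition fails at a point for all $n$. Two values $n\ne n'$ then share the same $k$. Subtract, use \eqref{eq:Jn}, and replace $k$ by $(n-n')k$. We find that $D_k\JJ_\infty$ and $D_k\JJ_{\rm h}$ are $O(\eps^{-B}\rho)$-close to integers $k_3$ and $k_4$, and all four integers are tame. In the coordinates $(L,J=\JJ_\infty)$ we have $D_k=k_1\pa_L+(D_k\JJ_\infty)\pa_J$ and $D_k\La=k_2$. Hence $(k_1,k_3)\ne0$, and the two functions
\begin{align*}
g_0&=\al(k_1\pa_L+k_3\pa_J)(\eps\La)-\eps\al k_2,\\
g_1&=(k_1\pa_L+k_3\pa_J)\JJ_{\rm h}-k_4
=k_1\AAA+(k_3-k_1\Ga)\AAA'-k_4+o(|k_1|+|k_3|)
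\end{align*}
are $O(\eps^{-B}\rho)$ at this point.

If $\eps\al|k_3|\le|k_1|$, then $g_0=k_1(f_0'(l)+o(1))+\mathrm{const}$. Since $f_0''\ne0$, the point is $O(\eps^{-B}\rho)$-close to a graph $l=l(\Ga)$ whose derivatives are $o(1)$. Along this graph, the first two derivatives of $g_1$ are, up to $o(|k_1|+|k_3|)$,
\[
(k_3-k_1\Ga)\AAA''\qquad\text{and}\qquad(k_3-k_1\Ga)\AAA'''-k_1\AAA''.
\]
One of them has modulus at least $c(|k_1|+|k_3|)$.

If $\eps\al|k_3|>|k_1|$, then $g_1=k_3(\AAA'+o(1))+\mathrm{const}$, and the point is close to a graph $\Ga=\Ga(l)$ whose derivatives are $o(1)$. Along this graph,
\[
g_0=k_1f_0'(l)+\eps^2\al^2k_3\big(c\,l^3+o(1)\big)+\mathrm{const}.
\]
The Wronskian of $f_0''=3l(l^2-1)^{-5/2}$ and $l^2$ does not vanish. So one of the first two derivatives of $g_0$ has modulus at least $c(|k_1|+\eps^2\al^2|k_3|)$.

In both cases the third derivative has a matching upper bound, so $\Ga$ is confined to a set of measure $O(\eps^{-B}\sqrt\rho)$. The number of quadruples of integers is tame. Hence the union of these sets has measure $o(1)$ when $\rho$ is a high enough power of $\eps$.
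\end{proof}

\section{Splitting of separatrices and diffusion}

The accuracy of our normal forms and the lower bound for the splitting will be, respectively,
\[
\eta=\exp(-\al^{-3})\qquad\text{and}\qquad\kappa=\exp(-\al^{-2}\eps^{-2}).
\]
Note that $\eta$ is smaller than any fixed power of $\kappa$.

\subsection{Normal forms and transitions}

Let $(\varphi,\tl,\psi)$ be the angles conjugate to $(L,\La,J)$ on the tori over $\PP_n$, with the origin at a fixed point of the reversor. We rescale $\psi$ so that it is the secular time $s$. Along these tori, and along the heteroclinic orbits if the angles are continued linearly in time, we have
\begin{equation}\label{eq:angles}
\ell=\tl+O(\eps),\qquad\text{and}\qquad u=\varphi+O(1)\ \text{ where $w$ is large}.
\end{equation}
The corrections depend on $s$ only, and the estimates hold in the complex domains of Lemma~\ref{lm:pole}. The second one is part of that lemma. For the first, note that $\pa_\nu K$ is a constant multiple of $K$ up to $O(\|X\|^3)$. So the non-constant part of $d\ell/ds$ is $O(\eps\|X\|^3/\al)$. Its integral over an excursion is $O(\eps)$, and near $\PP_\infty$ it converges exponentially to a periodic function.

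\begin{lemma}\label{lm:nf}
Let $I_0$ belong to the segment $\Ga=\Ga_0$, and let $n$ be given by Lemma~\ref{lm:res}. Near the corresponding torus there is a real analytic symplectic chart $(\varphi,\tl,\psi,L,\La,J,\aaa,\bbb)$ in which
\[
\HH=\mathcal N(L,\La,J,\aaa\bbb)+O(\eta).
\]
For some $r=\eps^B$, it is holomorphic for actions within $r^2$ of those of the torus, $|\aaa|,|\bbb|\le r$, and
\begin{equation}\label{eq:strip}
|\Im\varphi|\le1,\qquad|\Im\tl|\le\Im\ell_*-\de^2,\qquad|\Im s|\le\Im s_\test-\al .
\end{equation}
The reversor changes the signs of the angles, fixes the actions, and exchanges, up to sign, the stable coordinate $\aaa$ and the unstable coordinate $\bbb$. The chart is $O(\eps^{3M-B})$-close to $\Phi\circ\Psi_0$, where $\Psi_0$ is a similar chart for $\HH_0$, which preserves $L$ and $\La$ and commutes with their flows.
\end{lemma}

By a chart we mean a local diffeomorphism whose derivative and inverse derivative are tame. It need not be injective.

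\begin{proof}
By Lemma~\ref{lm:per}, the stable and unstable directions of $\PP_n$ make an angle at least $c\al$, and their growth along any part of a period is that of $\PP_\infty$ up to a tame factor. So the normalized Floquet vectors form a tame frame. If the multipliers are negative we cover $\PP_n$ twice. The bounds extend to complex $s$ by Gronwall's lemma, since $\int|w|\,|ds|=O(|\log\eps|)$. Action-angle coordinates and this frame give a symplectic identification along the family of tori. Moser's deformation argument extends it to a symplectic chart of radius $\eps^B$, equivariant under the two circle actions and the reversor.

Divide $\aaa,\bbb$ by $r$, and the Hamiltonian and the increments of the actions by $r^2$. Up to a constant, $\HH_0$ becomes $\mathcal N_0+O(\eps^{-B}r)$, where $\mathcal N_0$ is linear in the actions and in $\aaa\bbb$. Consider the Fourier--Taylor monomials of order at most $k_*/2$ in $(\varphi,\tl)$ which are not functions of the actions and $\aaa\bbb$. On them, the eigenvalues of $\{\cdot,\mathcal N_0\}$ have modulus at least $\eps^B$. This follows from hyperbolicity if the degrees in $\aaa$ and $\bbb$ differ. Otherwise it follows from Lemma~\ref{lm:res}, applied to $2k$ in the case of a double cover.

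Remove these monomials by a Lie transform, shrinking the domain by $\al^5$. The new remainder is at most the old one times $\eps^{-B}(r+e^{-k_*\al^5/2})$. This factor is less than $1/2$ when $r$ is a suitable power of $\eps$. After $2\al^{-3}$ steps the remainder is $O(\eta)$, and the domain has shrunk by $2\al^2$. This defines $\Psi_0$.

By \eqref{eq:small} and \eqref{eq:angles}, $\|X\|=o(1)$ on a neighborhood of \eqref{eq:strip}. The image of $\Psi_0$ thus lies in a fixed compact subset of $\UU$, where $\HH\circ\Phi=\HH_0+O(\eps^{3M})$. Now repeat the iteration, starting from this remainder. Every step preserves reality and reversibility.
\end{proof}

On the level $\HH=\al$, each section $s=\mathrm{const}$ has coordinates $(\theta,I,\aaa,\bbb)$, with $\theta=(\varphi,\tl)$. Take two charts, possibly equal, and a real $I$ within $r^3$ of both centers. Translate $s$ in each chart so that the middle of the test excursion of the heteroclinic orbit corresponds to $s=0$. For $T_0=B|\log\eps|$ and $|s+T_0|\le1$, this orbit goes from the section $s$ of the first chart to the section $s+2T_0$ of the second, with $|\aaa|,|\bbb|\le r/10$ at both ends.

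By Gronwall's lemma, the flow of $\HH_0$ between these sections is tame on an $\eps^B$-neighborhood of the orbit. By Lemma~\ref{lm:per}, so is $(\pa\bbb'/\pa\bbb)^{-1}$, where primes denote values at arrival. The flow of $\HH$ is $O(\eps^{3M-B})$-close to that of $\HH_0$. It can thus be written in the cross form
\[
(\theta,I,\aaa,\bbb')\mapsto(\theta',I',\aaa',\bbb),
\]
with tame $C^2$ bounds. Setting $\aaa=\bbb'=0$ defines a symplectic \emph{scattering map} $(\theta,I)\mapsto(\theta',I')$, with $I'=I+O(\eps^{3M-B})$.

\begin{proposition}\label{prop:split}
For every such $I$ there are real $\theta$ and $s$, $|s+T_0|\le 1$, at which
\[
\Big|\det\frac{\pa I'}{\pa\theta}\Big|\ge\kappa .
\]
\end{proposition}

The proposition holds for every $I$, with no exceptional set. This matters, since a single exceptional curve could block the drift. It is proved in Sections~\ref{sec:coll} and~\ref{sec:proof}.

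\subsection{Proof of Theorem \ref{thm:main}}

Write $I\to I'$ if there is a transition as above, or the image of one by the reversor, from $I$ to $I'$ with $|\det\pa I'/\pa\theta|\ge\kappa/2$. Within one chart this relation is symmetric. Indeed, the reversor preserves the chart and the actions, and the blocks $\pa I'/\pa\theta$ of a symplectic map and $\pa I/\pa\theta'$ of its inverse are opposite transposes.

By Proposition~\ref{prop:split}, $I\to I'$ for some $I'$. By the inverse function theorem in $\theta$, also $I_1\to I'$ whenever $\|I_1-I\|\le\kappa^3$. Thus $I\to I'\to I_1$, and we can move in any direction inside a chart. The proposition also lets us pass to a neighboring chart. Cover the segment $\Ga=\Ga_0$ by a tame number of charts whose centers are $r^3/10$ apart. We obtain a chain
\[
\cdots\to I_j\to I_{j+1}\to\cdots
\]
which stays close to the segment and visits in turn the points where $f_0(l)^2=A_k$, with at most $\eps^{-B}\kappa^{-3}$ transitions between two visits. Let $\theta_j$ be the departure angle of the $j$-th transition.

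Between two transitions we stay in a chart for a secular time $T_j\in[\kappa^{-4},2\kappa^{-4}]$, chosen so as to lead from the arrival section to the next departure section. In the chart,
\[
\frac{d\theta}{ds}=\varpi(I,\aaa\bbb),\quad\frac{dI}{ds}=0,\quad
\frac{d\aaa}{ds}=-\hat\la(I,\aaa\bbb)\,\aaa,\quad\frac{d\bbb}{ds}=\hat\la(I,\aaa\bbb)\,\bbb,
\]
up to $O(\eps^{-B}\eta)$ in $C^1$, with $\hat\la\asymp1$. By Lemma~\ref{lm:per}, $\pa_I\varpi$ has a tame inverse. Prescribe $(\theta,\aaa)$ at the beginning of the stay and $(I,\bbb)$ at its end. Since $e^{-\hat\la T_j}\le\eta$ and $\eta T_j^2$ is negligible, the integral equations of this boundary value problem define a contraction. The solution depends continuously on the data and, up to $O(\sqrt\eta)$, satisfies
\[
\aaa_{\rm end}=\bbb_{\rm beg}=0,\qquad I_{\rm beg}=I_{\rm end},\qquad
\theta_{\rm end}=\theta_{\rm beg}+T_j\varpi(I_{\rm end},0).
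\]

We look for an orbit whose $j$-th transition has the data $(\theta_j+\hat\theta_j,I_j+\hat I_j,\aaa_j,\bbb'_j)$, with
\begin{equation}\label{eq:box}
\|\hat\theta_j\|\le\kappa^2,\qquad\|\hat I_j\|\le\kappa^{7/2},\qquad|\aaa_j|,|\bbb_j'|\le\kappa^{10}.
\end{equation}
With suitable lifts of the angles, the matching conditions read
\begin{gather*}
\aaa_{j+1}=O(\sqrt\eta),\qquad\bbb_j'=O(\sqrt\eta),\\
\frac{\pa I'}{\pa\theta}(\theta_j,I_j)\,\hat\theta_j
=\hat I_{j+1}+O\big(\eps^{-B}(\|\hat I_j\|+\|\hat\theta_j\|^2+\kappa^{10})\big),\\
T_j\,\pa_I\varpi(I_{j+1},0)\,\hat I_{j+1}=O(1)+O(\eps^{-B}T_j\|\hat I_{j+1}\|^2).
\end{gather*}
Solve for the unknowns on the left. This defines a continuous map of the product of the boxes \eqref{eq:box}, whose values satisfy $\|\hat\theta_j\|\le\eps^{-B}\kappa^{5/2}$ and $\|\hat I_j\|\le\eps^{-B}\kappa^4$. It sends this product into itself, so it has a fixed point by the Schauder--Tychonoff theorem.

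The resulting solution follows the chain. The time between two visits is at most $\eps^{-B}\kappa^{-7}\le\exp(m_1^{-3})$. Along it $\nu=1/l+o(1)$, the inner Keplerian energy is $-\nu^2/2+o(1)$, and the outer angular momentum is $C+o(1)$. Finally, by \eqref{eq:sep}, $e_1^2\le1-5\Ga_0^2/3+o(1)\le43/48+o(1)$. This proves the theorem.\qed

\section{Passage near a complex double collision}\label{sec:coll}

\subsection{Location of the collision}

Let $\ga$ correspond to the test excursion, and put
\[
s=s_\test+\frac L\de(\xi-i),\qquad\text{so that}\qquad Lw=\frac\de{1+i\xi}.
\]
Where $w$ is large, call $x(\xi)$ the value of $x$ along the excursion. Up to $O(\al)$ we may set $L=0$ in \eqref{eq:ellipse}. For real $u$, the inner ``ellipse'' is then the segment with endpoints
\[
Q_\pm=-\bA\pm\frac{\bA\times\bG}{|\bA|},\qquad Q_\pm\cdot Q_\pm=0,
\]
along which $P=\nu\,\bA\times\bG/\bA^2$ is constant. Let $\mathcal C(x)$ be the set of $\ell$, with $|\Re\ell|\le\pi$ and $0\le\Im\ell\le\Im\ell_*$, such that $(S(\ell)-q)^2=0$ for some $q$ in the triangle with vertices $0$ and $Q_\pm/\nu$. If the vertical segment from $\ell$ to the real axis avoids $\mathcal C(x)$, the corresponding points with $u$ real belong to $\UU$.

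Put $\vartheta=\arctan\sqrt{2/3}$ and, for real $\xi$,
\[
y_\pm(\xi)=\Re\frac{e^{i(\ga\pm\vartheta)}}{1+i\xi}
=\tfrac12\cos(\ga\pm\vartheta)+\tfrac12\cos(\ga\pm\vartheta-2\arctan\xi).
\]
For both $\ga=0$ and $\ga=\pi$, the function $y_\pm$ has a unique minimum, at a point $\xi_\pm$, and $\xi_-=-\xi_+\ne0$. At this point
\begin{equation}\label{eq:min}
y_\pm<\min(0,y_\mp),\qquad y_\pm''>0,\qquad\text{and moreover}\qquad y_+'''(\xi_+)=-y_-'''(\xi_-)\neq0 .
\end{equation}

\begin{lemma}\label{lm:geo}
There is $c_4>0$ such that, for real $\xi$, the minimum of $\Im\ell$ on $\mathcal C(x(\xi))$ is
\[
\Im\ell_*+c_4\de\min(0,y_+,y_-)+O(\de^{3/2}).
\]
For $\xi$ in a complex neighborhood of $\xi_\pm$ independent of $\de$, the equation $(S(\ell)-Q_\pm/\nu)^2=0$ has a simple root
\begin{equation}\label{eq:root}
\ell^\pm(x(\xi))=\ell_*+\frac{ic_4\de\,e^{i(\ga\pm\vartheta)}}{1+i\xi}+O(\de^{3/2}).
\end{equation}
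For real $\xi$ in this neighborhood, it is the only lowest point of $\mathcal C(x(\xi))$. At this root, with $q=Q_\pm/\nu$ and $D=S-q$, the products $q\cdot P$, $D\cdot P$ and $q\cdot D$ are non-zero.
\end{lemma}

\begin{proof}
Expanding Kepler's equation at $\ell_*$ gives
\begin{gather*}
S=S_*+O(|\ell-\ell_*|^{1/2}),\qquad S_*=a_2\frac{1-e_2^2}{e_2}(1,i,0),\\
S\cdot S=2ia_2^2\sqrt{1-e_2^2}\,(\ell-\ell_*)+O(|\ell-\ell_*|^{3/2}).
\end{gather*}
For $\|q\|=O(\de)$, the roots of $(S-q)^2=0$ therefore satisfy
\[
\ell-\ell_*=-i\,\frac{\sqrt{1-e_2^2}}{a_2e_2}\,(q_x+iq_y)+O(\de^{3/2}).
\]
Where the right-hand side has imaginary part at most $-c\de$, the root is simple and holomorphic in $q$, and the formula may be differentiated with an error $O(\de^{1/2})$. By \eqref{eq:pole},
\[
(Q_\pm)_x+i(Q_\pm)_y=-\frac{Lw}{\sqrt6}\,e^{i(\chi_\ga\pm\vartheta)}+O(\de^2).
\]
Together with \eqref{eq:min}, this gives the assertions about $\mathcal C$. Finally, $q\cdot P=\pm|\bA|$. The products $D\cdot P$ and $q\cdot D$ equal $S_*\cdot P\asymp1$ and $S_*\cdot q\asymp\de$, up to a relative error $O(\de^{1/2})$.
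\end{proof}

The constant $\de$ is now fixed, and later constants may depend on it.

\subsection{The return map}

Fix $(x_0,\nu_0)$ as in Lemma~\ref{lm:geo}, with $\nu_0$ real and $\xi$ real and close to $\xi_\pm$. These points range over a compact set, on which all the estimates below are uniform. The section $\Sigma=\{u=0\}$ of the level $\HH=\al$ has coordinates $(\ell,x,\nu)$. Let $f$ be the return map obtained by letting $u$ increase by $2\pi$. Away from collisions, it increases $\ell$ by approximately
\[
\tau=2\pi\al\eps\,a_2^{-3/2}\nu^{-3}.
\]
In the description of domains, $\tau$ is evaluated at $\nu_0$.

\begin{lemma}\label{lm:map}
There are $\de'>0$ and holomorphic functions $\ell_p=\ell^\pm+O(\eps)$ and $b\asymp1$ of $(x,\nu)$, on a fixed neighborhood of $(x_0,\nu_0)$, with the following property. Put $\Delta=\ell-\ell_p$. The map $f$ extends holomorphically to $\tau/8\le|\Delta|\le\de'$, $\Im\Delta\le|\Re\Delta|$, where
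\begin{align}
\Delta\circ f-\Delta&=\tau\big(1+O(\eps^{1/2})\big),\label{eq:f1}\\
x\circ f-x&=O(\tau\eps/|\Delta|),\label{eq:f2}\\
\nu\circ f-\nu&=\tau\eps^2\Big(\frac b\Delta+O\Big(\frac{\eps^{1/2}}{|\Delta|}+\frac1{|\Delta|^{1/2}}\Big)\Big).\label{eq:f3}
\end{align}
\end{lemma}

\begin{proof}
We exchange the roles of the two attractions. That of body $2$ is treated exactly, and the mutual attraction $-\al/|q|$ of the inner pair is the perturbation. As in Lemma~\ref{lm:av}, $f$ is the identity when $\al=0$.

\smallskip\emph{Coordinates.} Put $D=S-\sigma_0q$, $\dot D=\eps Y-\sigma_0P$, $\varrho=|D|$ and $R=q\cdot q$. The pairs $(D,\dot D)$ and $(\sigma_0S+\eps^2q,\sigma_0Y+\eps P)$ commute, and each is canonical up to a constant factor. Regularize the first one with a second copy of $\OO$. Then $\varrho$, $R$,
\[
\EE=\varrho\,\big(H|_{\al=0}+\tfrac12\big)
\]
and the Poisson bracket are holomorphic near the collision, jointly in $\eps$. Our orbits are those of $\EE-\al\varrho/\sqrt R$ on its zero level.

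In this proof, a prime is the derivative along the flow of $\EE$. We have $R'=2\varrho\,q\cdot P$. For $\eps=0$, at the collision, $R=R'=0$, while $\varrho'=-D\cdot P$ and $R''=2\varrho'\,q\cdot P$ are non-zero by Lemma~\ref{lm:geo}. The Morse lemma with parameters gives
\[
R=\Delta_0+v^2,\qquad \Delta_0'=0,\qquad v'\ne0 .
\]
We complete $v$ by first integrals $y$ of $\EE$, namely $\EE$ itself and the values of $(\ell,x,\nu)$ where the orbit meets $\{u=0\}$. By Lemma~\ref{lm:geo} again, $\Delta_0$ has a simple zero in $\ell$, at $\ell^\pm+O(\eps)$.

We need two identities. First, $\{R',R\}$ is a multiple of $R$, and $v=R'/2v'$. So $\{v,R\}$ belongs to the ideal $(R,v)$, and
\begin{equation}\label{eq:ideal}
\{\Delta_0,R\}\in(vR,v^2),\qquad\{\Delta_0,\varrho\}\in(v).
\end{equation}
Second, the regularity of the vector $\bA$ on the second cone implies that, at $\varrho=0$,
$(D\cdot\dot D)\,\varrho\dot D=\frac12(\varrho\dot D^2)\,D$. There $\varrho\dot D^2$ is a constant multiple of $\EE+\eps^2m_2/\sigma_0$, and $q'$ is a constant multiple of $\varrho\dot D$. Since $q\cdot D\neq0$, the value of $R'$, and hence of $v$, at $\varrho=0$ is $\EE+\eps^2m_2/\sigma_0$ times a unit, that is, a non-vanishing holomorphic function. Thus
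\begin{equation}\label{eq:rho}
\varrho=\varrho_0(y)+O(v),\qquad\varrho_0=\text{unit}\cdot(\EE+\eps^2m_2/\sigma_0).
\end{equation}

The path which defines $f$ comes from a small fixed $v_1$ to the disc $|v|\le2|\Delta|^{1/2}$, turns around one zero of $R$, and goes back to $v_1$. We choose it so that $R\asymp\mm^2$, where $\mm=|v|+|\Delta|^{1/2}$. The rest of the loop avoids $\varrho=0$ and, after a small deformation, $R=0$. Along the path $\EE=\al\varrho/\sqrt R=O(\sqrt\al)$, and the perturbed equations are
\begin{equation}\label{eq:dy}
\frac{dy}{dv}=\frac\al{v'}\Big(\frac{\varrho\{y,R\}}{2R^{3/2}}-\frac{\{y,\varrho\}}{R^{1/2}}\Big)
\Big(1+O\Big(\frac\al\mm+\frac{\al\eps^2}{\mm^2}\Big)\Big).
\end{equation}
By \eqref{eq:ideal} and \eqref{eq:rho}, the equation for $\Delta_0$ is much less singular:
\begin{equation}\label{eq:dD}
\frac{d\Delta_0}{dv}=\pm\al U(y,v)+O\Big(\frac{\al\eps^2}\mm+\frac{\al|\Delta|}{\mm^2}\Big).
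\end{equation}
Here $U$ is holomorphic, and the sign is $+$ on the way in and $-$ on the way out. Let $\al\Theta_1(y)$ be the first order change of $\Delta_0$ between $\Sigma$ and $v=v_1$, plus $\al\int_{v_1}^0U\,dv$. It is holomorphic across $\Delta_0=0$. We define $\ell_p$ by the factorization on $\Sigma$
\[
\tilde\Delta:=\Delta_0+\al\Theta_1=\text{unit}\cdot(\ell-\ell_p).
\]

\emph{The case $|\Delta|\ge\eps^6$.} The perturbing vector field is $O(\al\eps^{-9})$ and its derivative is $O(\al\eps^{-15})$. So $f$ changes each coordinate $F$ by
\[
-\al\{F,\BB\}+O(\al^2\eps^{-24}),\qquad\BB=\oint\frac{dt}{|q|},
\]
where $t$ is the time of \eqref{eq:H} and the integral is taken along the closed loop with $\al=0$. The remainder is $O(\al\eps^6)$. The part of $\BB$ near the collision is $\int\varrho\,dv/(v'\sqrt{\Delta_0+v^2})$. Splitting $\varrho/v'$ into its even and odd parts shows that
\[
\BB=\BB_0+\BB_1\log\Delta_0,
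\]
with $\BB_0,\BB_1$ holomorphic, and $\BB_1=\pm\varrho_0/v'\asymp\eps^2$ at $\Delta_0=0$.

On a circle $|\Delta_0|=\mathrm{const}$, each determination of $\BB$ is the period of a closed orbit of $\HH=\nu L+\eps^2W$ on the level $0$, along a path where $W$ is bounded. So it equals $2\pi/\nu+O(\eps^2)$. Comparing two determinations and using the maximum principle, we get $\BB_1=O(\eps^2)$ and $\BB_0=2\pi/\nu+O(\eps^2)$. On $\Sigma$, by \eqref{eq:form}, $x$ commutes with $\ell$ and $\nu$, and $-\al\{\ell,2\pi/\nu\}=\tau$. Formulas \eqref{eq:f1}--\eqref{eq:f3} follow, where $b$ is $\nu^2\BB_1/2\pi\eps^2$ at $\Delta_0=0$. In \eqref{eq:f1} the error is in fact $O(\al\eps^2|\log\eps|)$.

\smallskip\emph{The case $\tau/8\le|\Delta|\le\eps^6$.} By \eqref{eq:dy}, along each of the two legs $y$ differs from its value at $v_1$ by $O(\al\eps^2/\mm^2+\al/\mm)=O(\eps)$. Inserting this in \eqref{eq:dD} and integrating, we find
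\[
\Delta_0(v)=\tilde\Delta+O(\al\mm+\al\eps^2|\log\eps|)=\tilde\Delta+O(\mm^2\eps|\log\eps|)
\]
along the path, where $\tilde\Delta$ is the initial value. By continuation this justifies $R\asymp\mm^2$, and shows that $f$ is defined.

The main term of the integral of \eqref{eq:dy} is obtained by freezing the numerator and $v'$ at $v=\Delta_0=0$, and using
\[
\int\frac{dv}{(\tilde\Delta+v^2)^{3/2}}=\pm\frac2{\tilde\Delta}+O(1).
\]
It is $O(\al\eps^2/|\Delta|)$, and it is the polar part of the first order term found above. The other terms are $O(\al|\Delta|^{-1/2}+\al\eps^3|\log\eps|/|\Delta|)$. For $y=\nu$ all the terms carry another factor $\eps$, because $\nu$ commutes with every function when $\eps=0$. This proves \eqref{eq:f2} and \eqref{eq:f3}.

Finally, integrate \eqref{eq:dD}, freezing $y$ at its initial value on the way in and at its final value on the way out. This gives
\[
\tilde\Delta\circ f-\tilde\Delta=\al\,\Theta(y\circ f)+O(\al\eps^2|\log\eps|),
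\]
with $\Theta$ holomorphic across $\Delta_0=0$. On $|\Delta|=\eps^6$, the previous case shows that $\al\Theta=\tau\,\pa_\ell\tilde\Delta+O(\al\eps^2|\log\eps|)$. By the maximum principle this holds inside as well. Dividing by the unit, which changes by $O(\tau\eps/|\Delta|)$, we obtain \eqref{eq:f1}.
\end{proof}

\subsection{The exchange of energy}

Near a point of $\Sigma$ whose loop lies in $\UU$, define coordinates $(\zeta,\hat x,\hat\nu)$ as follows. Apply $\Phi^{-1}$, follow the flow of $\HH_0$ until $\ell=\ell_*$, and call $-2\pi\zeta$, $\hat x$ and $\al/\hat\nu$ the values of $u$, $x$ and $L$ there. On fixed neighborhoods,
\begin{equation}\label{eq:fatou}
\tau\zeta=\ell-\ell_*+O(\eps),\qquad\hat x=x+O(\eps),\qquad\hat\nu=\nu+O(\eps^2),
\end{equation}
and $f$ is the translation $\zeta\mapsto\zeta+1$ up to $O(\eps^{3M-B})$. These coordinates are available on both sides of the collision. Put $N=\lfloor\de'/2\tau\rfloor$.

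\begin{proposition}\label{prop:kick}
For $\hat x$ in a fixed neighborhood of $x_0$ and $|\hat\nu-\nu_0|\le\eps$, there are holomorphic functions $\zeta_p$ and $\mathbf c$ of $(\hat x,\hat\nu)$ such that
\[
f^{2N}(\zeta-N,\hat x,\hat\nu)=(\zeta+N,\hat x,\hat\nu)+\mathbf c\,E+O\big(\eps^{-B}(|E|^2+\eps^{3M})\big),
\qquad E=e^{-2\pi i(\zeta-\zeta_p)},
\]
when $|\Re(\zeta-\zeta_p)|\le1$ and $-\de'/5\tau\le\Im(\zeta-\zeta_p)\le-2$. Moreover $\tau\zeta_p=\ell^\pm(\hat x)-\ell_*+o(1)$, the vector $\mathbf c$ is tame, and its $\hat\nu$-component satisfies $c_\nu\asymp\eps^2$.
\end{proposition}

\begin{proof}
Number the iterates from $j=-N$ to $j=N$, and write $(\Delta^j,x^j,\nu^j)$ for their coordinates. Suppose that $\Delta^0$ lies in the convex region
\[
|\Re\Delta|\le|\Im\Delta|+3\tau,\qquad-\de'/3\le\Im\Delta\le-\tau/3 .
\]
By Lemma~\ref{lm:map} the whole orbit lies in the domain of $f$, with $\Delta^j=\Delta^0+j\tau(1+O(\eps^{1/2}))$. In particular $|\Delta^j|\ge c\tau\langle j\rangle$, where $\langle j\rangle=1+|j|$, and $(x^j,\nu^j)$ varies by $O(\eps|\log\eps|)$. By Lemma~\ref{lm:geo}, the loops of the two end points lie in a compact subset of $\UU$.

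Put $\mathsf U_j=\tau^{-1}\pa_\zeta\Delta^j$ and $\mathsf V_j=\pa_\zeta(x^j,\nu^j)$. By \eqref{eq:fatou}, $\mathsf U_{-N}=1+O(\eps)$ and $\mathsf V_{-N}=O(\tau\eps)$. Cauchy estimates in \eqref{eq:f1}--\eqref{eq:f3} give
\[
\mathsf U_{j+1}-\mathsf U_j=O\Big(\frac{\eps^{1/2}|\mathsf U_j|}{\langle j\rangle}+\|\mathsf V_j\|\Big),\qquad
\mathsf V_{j+1}-\mathsf V_j=O\Big(\frac{\eps|\mathsf U_j|}{\langle j\rangle^2}+\frac{\eps\|\mathsf V_j\|}{\langle j\rangle}\Big).
\]
Since $\sum\langle j\rangle^{-1}=O(|\log\eps|)$, induction yields
\[
\begin{array}{lll}
\mathsf U_j=1+O(\eps^{1/3}),&\mathsf V_j=O(\eps/\langle j\rangle)&\text{for }j\le0,\\[2pt]
\mathsf U_j=1+O(\eps^{1/3}+\eps j),\quad&\mathsf V_j=O(\eps)&\text{for }j\ge0 .
\end{array}
\]
In particular $\pa_\zeta\Delta^0=\tau(1+o(1))$. By continuation from the lower part of the convex region, $\zeta\mapsto\Delta^0$ has a holomorphic inverse on all of it. Define $\zeta_p$ by $\Delta^0=-i\tau$ at $\zeta=\zeta_p-i$. Its asymptotic value follows from \eqref{eq:fatou}. With $z=\zeta-\zeta_p$, we have $\Delta^0=\tau z(1+o(1))$ on the rectangle $|\Re z|\le2$, $-\de'/4\tau\le\Im z\le-1/2$.

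Let $\mathbf g(z)=f^{2N}(\zeta-N,\hat x,\hat\nu)-(\zeta+N,\hat x,\hat\nu)$. On $\Im z=-1$, differentiate \eqref{eq:f3} with respect to $\zeta$ and sum over $j$. The terms other than $-\tau^2\eps^2b\,\mathsf U_j/(\Delta^j)^2$ add up to at most a constant times
\[
\eps^2\sum_j\Big[\frac{\|\mathsf V_j\|}{\langle j\rangle}
+\Big(\frac{\eps^{1/2}}{\langle j\rangle}+\frac{\tau^{1/2}}{\langle j\rangle^{1/2}}\Big)
\Big(\frac{|\mathsf U_j|}{\langle j\rangle}+\|\mathsf V_j\|\Big)\Big]=o(\eps^2).
\]
By \eqref{eq:fatou}, replacing $\nu$ by $\hat\nu$ at the two ends changes the derivative by $O(\eps^3)$. Therefore
\begin{equation}\label{eq:sin}
\pa_zg_\nu=-\eps^2b\sum_{j\in\ZZ}\frac1{(z+j)^2}+o(\eps^2)=-\frac{\eps^2\pi^2b}{\sin^2\pi z}+o(\eps^2).
\end{equation}

The function $\mathbf g$ is tame. It is $1$-periodic up to $O(\eps^{3M-B})$, because $f^{2N}$ commutes with $f$. It is $O(\eps^{3M-B})$ on the bottom side of the rectangle, where the whole orbit stays in a compact subset of $\UU$. Apply Cauchy's formula with the periodic kernel $(1-e^{2\pi i(z-z')})^{-1}$, on a rectangle of width $1$ whose top side lies on $\Im z'=-1$. The bottom side and the sum of the vertical sides contribute $O(\eps^{3M-B})$. Expanding the kernel on the top side, we get
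\[
\mathbf g(z)=\sum_{k\ge1}\mathbf c_ke^{-2\pi ikz}+O(\eps^{3M-B}),\qquad
\mathbf c_k=\int_{-1/2-i}^{1/2-i}\mathbf g(z')e^{2\pi ikz'}dz' .
\]
Take $\mathbf c=\mathbf c_1$. By \eqref{eq:sin}, $c_\nu=2\pi i\,\eps^2b+o(\eps^2)$.
\end{proof}

\section{Proof of Proposition \ref{prop:split}}\label{sec:proof}

Fix the real action $I$, and let $\DD(\varphi,\tl,s)=\det\pa I'/\pa\theta$. We continue $\DD$ to a complex point where it is only polynomially small, and then come back to the real domain. Let $\omega_\varphi,\omega_\ell,\omega_s$ be the frequencies of $(\varphi,\tl,s)$ for $\HH_0$. From now on we write $\tau$ for $2\pi\omega_\ell/\omega_\varphi$, which changes it by a factor $1+O(\eps^2)$.

\medskip\emph{Continuation in $s$.} Let $\varphi,\tl$ be real, and let $s$ belong to the rectangle
\[
\mathcal R_1=\{|\Re s+T_0|\le1,\ 0\le\Im s\le\Im s_\test-L/2\de\}.
\]
By Lemma~\ref{lm:pole} and \eqref{eq:angles}, the heteroclinic orbit of $\HH_0$, followed in real time, satisfies $\|X\|=O(\de)$ and $\Im\ell=O(\eps)$. So it stays in a compact subset of $\UU$. The linearized flow between any two of its points is tame, since $\int|w|\,|ds|=O(|\log\eps|)$. The construction of the scattering map therefore extends holomorphically to an $\eps^B$-neighborhood of these parameters, with $I'-I=O(\eps^{3M-B})$.

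\medskip\emph{Continuation in $\tl$.} Now consider a complex line
\begin{equation}\label{eq:line}
\varphi=0,\qquad s=\bar s+(\omega_s/\omega_\ell)\,\tl,\qquad|\Re\bar s+T_0|\le1/2 .
\end{equation}
On the orbit of $\HH_0$ issued from one of its points, the angle $\tl$ takes the value $\ell_*+2\pi j$ when $\xi=\xi_j:=\xi_0+jd$. Here $d\asymp\eps$ is real, and $\xi_0$ depends only on $\bar s$. We choose $\bar s$ so that $\xi_0$ is real. Then $\Im\bar s=\Im s_\test-L/\de+O(\tau)$.

Where $w$ is large, we deform the time path so that $u$ is real. By \eqref{eq:angles} this is a bounded deformation, and for real $\tl$ it takes place inside $\UU$. By Lemma~\ref{lm:geo}, as $\Im\tl$ increases the orbit first approaches a collision during passages $j$ for which $\xi_j$ is close to the minimum point of $\Im\ell^\pm(x(\xi))$. Call a passage \emph{critical} if $\xi_j$ lies in a fixed small interval around one of these two points, on which Proposition~\ref{prop:kick} applies. For the other passages, $\mathcal C$ is higher than the lowest collision by a fixed amount.

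For a critical passage, $\hat x$ is a holomorphic function of $\xi_j$. By \eqref{eq:angles} and Proposition~\ref{prop:kick}, the quantity $E$ takes the form
\begin{equation}\label{eq:Ej}
E_j=\exp\Big(i\varphi-\frac{2\pi i}\tau\big(\tl-2\pi j-Z_\pm(\xi_j)\big)\Big),\qquad
Z_\pm(\xi)=\ell^\pm(x(\xi))+o(1),
\end{equation}
with $Z_\pm$ holomorphic on a fixed disc. The formula also holds near the line \eqref{eq:line}. There $\xi_j$ is an affine function of the parameters, with $\pa_\varphi\xi_j=0$ and $\pa_{\tl}\,\xi_j=-d/2\pi$.

We can choose $\xi_0$ so that a single passage dominates. Let $\xi_0$ range over an interval of length $d$. By \eqref{eq:min} and \eqref{eq:root}, the functions $\Im Z_\pm$ are uniformly convex. So only boundedly many of the numbers $\Im Z_\pm(\xi_j)$ can come within $d^2$ of the smallest one. As a function of $\xi_0$, the difference of two of them has a first derivative of modulus at least $cd$ if the signs $\pm$ agree, and a third derivative of modulus at least $c$ if they do not. Hence, for some $\xi_0$, one of these numbers is smaller than all the others by at least $c\eps^3$. We denote it by $\Im Z(\xi_{j_0})$.

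Define $y_M$ by $|E_{j_0}|=\eps^M$ at $\Im\tl=y_M$, and put
\[
\mathcal R_2=\{|\Re\tl|\le1,\ 0\le\Im\tl\le y_M+\tau\}.
\]
Consider an $\eps^B$-neighborhood of the part of the line \eqref{eq:line} over $\mathcal R_2$. It is contained in \eqref{eq:strip}. There $E_{j_0}=O(\eps^M)$, and the other $E_j$ are $O(e^{-c\eps^3/\tau})$. Each part of the orbit is either covered by Proposition~\ref{prop:kick}, or lies in a fixed compact subset of $\UU$, where Lemma~\ref{lm:av} applies. Since the linearized flow and the number of passages are tame, the orbit of $\HH$ exists and ends $O(\eps^{M-B})$-close to that of $\HH_0$. The equation $\bbb'=0$ can still be solved for $\bbb$, which moves by $O(\eps^{M-B})$. So the scattering map extends holomorphically, with $I'-I=O(\eps^{M-B})$. In particular $|\DD|\le1$ on both rectangles.

\medskip\emph{The determinant at $\tl=iy_M$.} We work near this point of the line, with $s$ fixed. Since $L$ and $\La$ are first integrals of $\HH_0$, they change only during the passage $j_0$, up to $O(\eps^{3M-B})$. By Proposition~\ref{prop:kick},
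\[
L'-L=G_1(\tl)e^{i\varphi}+O(\eps^{2M-B}),\qquad
\La'-\La=G_2(\tl)e^{i\varphi}+O(\eps^{2M-B}),
\]
where $G_2=O(\eps^{M-B})$ and $G_1e^{i\varphi}=-\al\hat\nu^{-2}c_\nu E_{j_0}\asymp\al\eps^{M+2}$.

The scattering map is symplectic, so $dL'\wedge d\varphi'+d\La'\wedge d\tl'=0$ at fixed $I$. As $\pa\theta'/\pa\theta$ is the identity up to $O(\eps^{M-B})$, this gives $iG_2=\pa_{\tl}G_1+O(\eps^{2M-B})$. Hence
\[
\DD=e^{2i\varphi}G_1^2\,\pa_{\tl}^2\log G_1+O(\eps^{3M-B}).
\]
Now $c_\nu\asymp\eps^2$ on a fixed disc in $\xi$, so the derivatives of $\log c_\nu$ in $\xi$ are bounded. By \eqref{eq:Ej},
\[
\pa_{\tl}^2\log G_1=\Big(\frac d{2\pi}\Big)^2\Big(\frac{2\pi i}\tau Z''(\xi_{j_0})+O(1)\Big)\asymp\frac{\eps^2}\tau .
\]
Therefore $|\DD|\ge\eps^{2M+B}\ge\eps^{3M}$ at this point, if $M$ is large enough.

\medskip\emph{Back to the real domain.} Let $\kappa_0\le1$ be the maximum of $|\DD|$ over real $(\varphi,\tl,s)$ with $|s+T_0|\le1$. We use the two-constants theorem: if a holomorphic function is bounded by $1$ on a rectangle and by $\kappa_0$ on its bottom side, it is bounded by $\kappa_0^{\omega}$, where $\omega$ is the harmonic measure of that side.

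When $\tl\in[-1,1]$, the value of $s$ in \eqref{eq:line} lies at a distance at least $c\al$ from the top of $\mathcal R_1$, and away from its vertical sides. So $|\DD|\le\kappa_0^{c\al}$ on the bottom side of $\mathcal R_2$. The point $iy_M$ lies at a distance $\tau$ from the top of $\mathcal R_2$. Hence
\[
\eps^{3M}\le\kappa_0^{\,c\al\tau},\qquad\text{that is,}\qquad
\kappa_0\ge\exp\Big(-\frac{3M|\log\eps|}{c\,\al\tau}\Big).
\]
Since $\tau\asymp\al\eps$, we have $\kappa_0\ge\kappa$ for small $\eps$. This proves Proposition~\ref{prop:split}, and completes the proof of Theorem~\ref{thm:main}.\qed

\end{document}
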